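\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\Un}{\mathcal{U}}
\newcommand{\Pl}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rnd}[1]{\lfloor #1\rfloor_p}
\newcommand{\OVH}{\textup{OVH}}
\newcommand{\LWE}{\textup{LWE}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\Key}{\mathrm{Key}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\negl}{\mathrm{negl}}

\title{Average-Case Fine-Grained Complexity of\\ Orthogonal Vectors and Longest Common Subsequence}
\author{Claude}
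\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under the Orthogonal Vectors Hypothesis (OVH), the time complexity of the longest common subsequence problem (LCS) is known for every setting of its standard parameters [Bringmann, K\"unnemann SODA'18]. These bounds concern worst-case inputs. Tight reductions from the worst case to the average case are known in \textsf{P} for counting and algebraic problems. Finding one for a search or decision problem has been a main open question of the area.

We give such a reduction, assuming the polynomial hardness of Learning With Errors (LWE). Consider two lists of $n$ \emph{uniformly random} vectors in $\F_p^d$ with $p=\Theta(n^2)$, so that an orthogonal pair exists with constant probability. We show that finding one in time $n^{2-\varepsilon}d^{O(1)}$ is as hard as doing so on worst-case vectors, and in particular would refute OVH.

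As a consequence, for every $\varepsilon>0$ we obtain an explicit distribution on binary strings of length $\ell$ on which LCS cannot be solved in time $O(\ell^{2-\varepsilon})$. The two strings arise from independent random inputs by a fixed block substitution. Under slightly stronger forms of the two hypotheses, every superlinear bound in the multivariate classification of LCS holds on average.
\end{abstract}

\section{Introduction}

The textbook algorithm for the longest common subsequence (LCS) of two strings takes quadratic time. A polynomial improvement would give a strongly subquadratic algorithm for the Orthogonal Vectors problem (OV) \cite{ABV15,BK15}. Bringmann and K\"unnemann \cite{BK18} extended this lower bound to every special case obtained by restricting the parameters studied in the literature, and showed that in each case it is matched by an algorithm.

These results say that every fast algorithm fails on some input. They give no way to produce such an input, and they leave open that some fast algorithm is correct on almost every input that can be generated in near-linear time. For a problem that is routinely attacked with heuristics, this is a substantial gap. The known tight average-case lower bounds in \textsf{P} do not close it, because they use the random self-reducibility of low-degree polynomials and so apply to counting and evaluation. Dalirrooyfard et al.\ \cite{DLSV25} name the detection problems as the ultimate goal of that line of work. K\"uhnemann, Polak, and Rosen \cite{KPR25} note that no fine-grained worst-case to average-case reduction is known for decision or search problems like OV, and ask for one.

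This leads to the question studied here: \emph{Does the worst-case hardness of OV make search and decision problems such as LCS quadratically hard on average?}

\subsection{Our Approach and Informal Results}

We answer the question positively under the Learning With Errors (LWE) assumption. Our reduction encrypts each vector of a worst-case instance. A single inner product of two encrypted vectors tells whether the original vectors were orthogonal, and in every other respect the encrypted lists look random. We use LWE only against polynomial-time adversaries and with no particular exponent. The exponent $2$ in our bounds comes from OV. Since LWE follows from the worst-case hardness of lattice problems \cite{Reg09}, all our results can be based on worst-case hypotheses.

\paragraph{Results for orthogonal vectors.}
Take two lists of $n$ uniformly random vectors in $\F_p^d$, where $p=\Theta(n^2)$. Under LWE, an algorithm that finds an orthogonal pair with constant probability in time $n^{2-\varepsilon}d^{O(1)}$ yields an algorithm of the same kind for worst-case vectors over $\F_p$, over the integers, and over $\{0,1\}$. The hard distribution here is the uniform one, with nothing planted.

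\paragraph{Results for LCS.}
Replacing each random vector by a string gadget gives a pair of binary strings on which LCS takes essentially quadratic time on average. If an orthogonal pair is planted with probability $1/2$, then even success probability $1/2+n^{-o(1)}$ is out of reach. The same approach gives a hard distribution for every parameter setting of \cite{BK18} whose complexity is superlinear.

\paragraph{What is not shown.}
We do not remove the LWE assumption. We also do not obtain a hard distribution for \emph{Boolean} OV, so the conjecture of \cite{KPR25} remains open. Our strings consist of random blocks, and we make no claim about strings of uniformly random letters.

\subsection{Related Work on LCS}

Abboud et al.\ \cite{AHVW16} showed that LCS and edit distance can simulate branching programs. This allows us to pass from inner products modulo $p$ to strings. On the algorithmic side, randomness in the input often helps. Faster exact or approximate algorithms for edit distance are known for smoothed instances \cite{AK12}, for pseudorandom strings \cite{Kus19}, and for a random string and a noisy copy of it \cite{GS20}. Our results show that randomness alone does not suffice for exact computation.

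\subsection{(Average-Case) Hardness in \textsf{P}}

Earlier results fall into three groups.

\emph{Counting and evaluation.} Ball et al.\ \cite{BRSV17} gave the first fine-grained worst-case to average-case reductions, for the evaluation of polynomials. Later work treats counting cliques \cite{GR18,BBB19}, factored counting problems \cite{DLW20}, and parity problems \cite{DLSV25}.

\emph{Search and decision.} Boolean OV with independent entries of constant bias is solvable in strongly subquadratic time \cite{KW19}, and a planted variant is conjectured to be hard \cite{KPR25}. Brakerski, Stephens-Davidowitz, and Vaikuntanathan \cite{BSV21} derive average-case hardness of $k$-SUM from worst-case lattice problems, with an exponent that is not tight.

\emph{Cryptography as a reduction.} The work closest to ours is by Ilango and Lombardi \cite{IL25}. Assuming subexponentially secure indistinguishability obfuscation, they give a fine-grained worst-case to average-case reduction for circuit satisfiability. Their hard instances are general circuits, which LCS is not known to simulate. We follow their principle of combining cryptography with a worst-case hypothesis. We need only polynomial LWE, and we arrive at one inner product on uniform inputs. The idea of encoding one half of a search space as ciphertexts and the other half as keys is due to Brakerski et al.\ \cite{BJKPW18}, who used it for witness encryption.

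Our encoding is modeled on the inner-product predicate encryption of Agrawal, Freeman, and Vaikuntanathan \cite{AFV11}. That scheme hides a ciphertext's vector as long as no key is orthogonal to it. We need three further properties. The keys must be pseudorandom too, security must survive one orthogonal pair, and the keys, which are short vectors, must be made to look uniform.

\section{Preliminaries}

Intervals such as $[0,W)$ denote sets of integers. We write $x\leftarrow X$ for a sample from a distribution $X$, or a uniform sample from a set $X$. A quantity is \emph{negligible}, written $\negl$, if it is $n^{-\omega(1)}$. The distance between two distributions is their total variation distance. The Kronecker product satisfies $\ip{a\otimes s}{b\otimes w}=\ip ab\ip sw$. We write $L(x,y)$ for the length of an LCS of $x$ and $y$.

Throughout, $n$ is the length of the lists, $\lambda=\lambda(n)$ is an integer with $\log^2n\le\lambda\le n$, and
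\[ d:=4\lambda^3+2 \]
unless stated otherwise. Functions of $n$ such as $\lambda$, running times, and success probabilities are assumed to be computable in time $O(n)$. Algorithms are randomized. Success probabilities are taken over the input and the coins, and are required for all large $n$.

\subsection{Problem and Distribution Definitions}

Given two lists of $n$ vectors, the task is to find a pair of vectors, one from each list, with inner product zero. We call the problem \emph{OV} for vectors over $\{0,1\}\subseteq\Z$, \emph{$\Z$-OV} for integer vectors with entries of absolute value at most $H=n^{O(1)}$, and \emph{$\F_p$-OV} for vectors over $\F_p$.

\begin{defn}
In the \emph{uniform} distribution $\Un_p(n,n')$, the vectors $u_1,\dots,u_n$ and $v_1,\dots,v_{n'}$ are independent and uniform in $\F_p^d$. In the \emph{planted} distribution $\Pl_p(n,n')$, we choose a position $(i^*,j^*)$ uniformly and draw from $\Un_p(n,n')$ conditioned on $\ip{u_{i^*}}{v_{j^*}}=0$. For $n'=n$ we write $\Un_p$ and $\Pl_p$.
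\end{defn}

The prime $p$ is part of the input. An algorithm may output a list of positions, and it \emph{reports} every position in that list.

\subsection{Hardness Hypotheses}

\noindent\textbf{Orthogonal Vectors Hypothesis, $\OVH(\lambda)$:}
\emph{For no $\varepsilon>0$ can OV in dimension $\lambda$ be solved with bounded error in time $O(n^{2-\varepsilon})$.}

\medskip
By \emph{standard OVH} we mean $\OVH(\lceil n^\delta\rceil)$ for all $\delta\in(0,1)$. It is implied by the hypothesis of \cite{BK18}, read for randomized algorithms. By \cite{Wil05}, $\OVH(\lambda)$ holds for every $\lambda=(\log n)^{\omega(1)}$ unless CNF formulas with polynomially many clauses of unbounded width can be solved exponentially faster than by exhaustive search. We use no hypothesis on $k$-SAT for fixed $k$, for which a subexponential algorithm has recently been announced \cite{OAI26}.

Let $\chi$ be a Gaussian of standard deviation $\sqrt\lambda$, rounded to the nearest integer and conditioned on $[-\lambda,\lambda]$. The conditioning changes it only negligibly.

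\medskip
\noindent\textbf{Learning With Errors, $\LWE(\lambda)$:}
\emph{For every sequence of primes $q=n^{O(1)}$ and every $r=n^{O(1)}$, circuits of size $n^{O(1)}$ have negligible advantage in distinguishing $(A,A^\top s+e)$ from uniform, where $A\leftarrow\Z_q^{\lambda\times r}$, $s\leftarrow\chi^\lambda$, and $e\leftarrow\chi^r$.}

\medskip
By \emph{standard LWE} we mean $\LWE(\lceil n^\delta\rceil)$ for all $\delta\in(0,1)$. This is the usual polynomial hardness with polynomial modulus. It holds if polynomial-size quantum circuits cannot approximate the length of the shortest vector in a worst-case lattice within any polynomial factor \cite{Reg09,ACPS09}. Quasi-polynomial hardness with quasi-polynomial modulus gives $\LWE(\lambda)$ for some $\lambda=n^{o(1)}$.

Adding a known uniform secret shows that the hypothesis also holds for a uniform secret of any dimension at least $\lambda$. A hybrid argument extends it to polynomially many independent secrets with the same matrix.

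\section{Formal Statement of Results}

Our main technical result turns any instance with a unique solution into one that is as good as planted.

\begin{thm}[Uniformization]\label{thm:unif}
Assume $\LWE(\lambda)$. There is an algorithm that takes a prime $p\in[n^2,n^4]$ and two lists of at most $n$ nonzero vectors in $[-H,H]^\lambda$. In time $n\lambda^{O(1)}$ it outputs two lists of $n$ vectors in $\F_p^d$, together with injective maps from input positions to output positions. It has the following property.

Suppose that the input has exactly one orthogonal pair, and that some polynomial-time algorithm reports the planted position of $\Pl_p$ with probability $\gamma$. Then, run on the two output lists, that algorithm reports the image of the orthogonal pair with probability at least $(\gamma-O(1/n))/\lambda^{40}$.
\end{thm}

In the following, $C$ is a sufficiently large absolute constant. For a prime $p\in[4n^2,8n^2]$, an instance from $\Un_p$ has an orthogonal pair with probability at least $1/9-o(1)$, see Section~\ref{sec:ovhard}.

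\begin{thm}[Hardness for Uniform Vectors]\label{thm:ov}
Assume $\OVH(\lambda)$ and $\LWE(\lambda)$, and let $p$ be a random prime in $[4n^2,8n^2]$. Let $\varepsilon>0$, $T\ge n$, and $\gamma\ge n^{-1/3}$ satisfy $T/\gamma\le n^{2-\varepsilon}/\lambda^C$. Then no algorithm finds an orthogonal pair in $\Un_p$ in time $T$ with probability $\gamma$.
\end{thm}

The reduction does not need Boolean inputs, and so it gives an equivalence. In the next statement the dimension $d\ge3$ is arbitrary.

\begin{cor}[Equivalence]\label{cor:equiv}
Under standard LWE, if one of the following tasks can be solved in time $n^{2-\varepsilon}d^{O(1)}$ for some $\varepsilon>0$, then so can all of them.
\begin{enumerate}[label=(\roman*),nosep]
\item Solving $\Z$-OV in the worst case.
\item Solving $\F_p$-OV in the worst case, for primes $p=n^{O(1)}$.
\item Finding an orthogonal pair in $\Un_p$ with probability $1/10$, for a random prime $p\in[4n^2,8n^2]$.
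\end{enumerate}
\end{cor}

We now turn to strings.

\begin{thm}[Hardness for LCS]\label{thm:lcs}
Assume $\OVH(\lambda)$ and $\LWE(\lambda)$. There are two distributions $\mathcal D_1,\mathcal D_2$ on pairs $x,y$ of binary strings of length $n\lambda^{O(1)}$, samplable in time $n\lambda^{O(1)}$, such that for every $\varepsilon\in(0,1)$ no algorithm running in time $n^{2-\varepsilon}/\lambda^C$ computes $L(x,y)$
\begin{enumerate}[label=(\roman*),nosep]
\item with probability $0.99$ on $\mathcal D_1$, or
\item with probability $1/2+n^{-\varepsilon/4}$ on $\mathcal D_2$.
\end{enumerate}
In $\mathcal D_1$, the strings $x$ and $y$ are independent once a prime of $O(\log n)$ bits is fixed.
\end{thm}

Take $\lambda=\lceil n^\delta\rceil$ with $\delta$ small. Then standard OVH and standard LWE give, for every $\varepsilon>0$, a distribution on strings of length $\ell$ on which LCS has no $O(\ell^{2-\varepsilon})$-time algorithm. For $\lambda=n^{o(1)}$, a single distribution requires time $\ell^{2-o(1)}$.

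A \emph{parameter setting} in the sense of \cite{BK18} fixes each of the standard parameters of LCS to a power of the input size $\ell$, and may also fix the alphabet. It is \emph{non-trivial} if it has infinitely many instances. Let $\tau(\ell)$ denote the optimal worst-case running time that \cite{BK18} determines for the setting.

\begin{thm}[Hardness for All Parameter Settings]\label{thm:multi}
Assume $\OVH(\lambda)$ and $\LWE(\lambda)$ for some $\lambda=n^{o(1)}$. Consider a non-trivial parameter setting with $\tau(\ell)=\ell^{1+\Omega(1)}$. There is a distribution on its instances, samplable in time $\ell^{1+o(1)}$, on which computing $L(x,y)$ with probability $2/3$ requires time $\tau(\ell)^{1-o(1)}$.
\end{thm}

\section{Hardness Proof Overview}\label{sec:overview}

We outline the proof of Theorem~\ref{thm:unif} and state its two main lemmas. Fix $n$, $p$, and $H$, and set
\[ N:=\lambda^2,\qquad m:=\lambda^3,\qquad M:=2m,\qquad W:=M^{10},\qquad Q:=(npHM)^{40}. \]
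Thus $d=2M+2$. Let $q$ be any prime in $[Q^3,2Q^3]$, so that $q=n^{O(1)}$. Keys will come from the box
\[ \sK:=[0,4m^2W)^m\times[0,W)^m , \]
and every $k\in\sK$ has $\|k\|_1\le M^{13}$. It matters that this bound is polynomial in $\lambda$ alone, because the reduction will have to guess a number of this size.

We write $X\approx Y$ if circuits of size $n^{O(1)}$ distinguish $X$ from $Y$ with advantage $O(Q^{-1/2})$. The worst-case input and the position of its orthogonal pair may be hard-wired into these circuits.

\subsection{One-Sided Encoding}

The first step makes one list look uniform in $\Z_q^{M+1}$ and the other list look uniform in $\sK$.

\begin{lem}[One-Sided Encoding, Section~\ref{sec:onesided}]\label{lem:enc}
Let $\sA=(a_i)$ and $\sB=(b_j)$ be lists of at most $n$ nonzero vectors in $[-H,H]^\lambda$. There is an algorithm $\Enc(\sA,\sB)$ that in time $n\lambda^{O(1)}$ outputs a \emph{ciphertext} $(c_i,\alpha_i)\in\Z_q^M\times\Z_q$ for each $a_i$ and a \emph{key} $k_j\in\sK$ for each $b_j$. If $(i^*,j^*)$ is the only orthogonal pair, then the output is $\approx$ to the following \emph{ideal distribution}. All $c_i$, all $k_j$, and all $\alpha_i$ with $i\ne i^*$ are independent and uniform, and
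\[ \alpha_{i^*}=e'-\ip{c_{i^*}}{k_{j^*}}\qquad\text{with } e'\leftarrow[-Q^2,Q^2]. \]
\end{lem}

\begin{proof}[Proof Sketch]
We choose a secret matrix $\Gamma$ and a secret vector $g$. The key of $b$ is a short vector $k$ such that $\Gamma k+g$ is close to $b\otimes w$ for some $w$. The ciphertext of $a$ is a noisy copy of $(\Gamma^\top x,\ip gx)$, where $x=a\otimes s$ for a short random $s$. Then $\alpha+\ip ck$ is close to $\ip ab\ip sw$.

Keys with $\ip ab\ne0$ can be generated even when the part of $\Gamma$ used by $a$ is an LWE challenge, and this makes the ciphertexts pseudorandom. The one key with $\ip ab=0$ is accommodated by the choice of $g$. Once the ciphertexts no longer depend on $\Gamma$, the noise in the key equation makes the keys pseudorandom.
\end{proof}

\subsection{Symmetrization}

After rounding the ciphertexts to $\F_p$, the orthogonal pair has an inner product of size $O(M^{13})$, which we can guess. However, the keys are short and so are visibly not uniform over $\F_p$.

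We therefore encode the instance twice, with the roles of the lists exchanged. Each left item then holds a ciphertext $c$ and a key $k'$, and each right item holds a key $k$ and a ciphertext $c'$. For every matrix $S$ we have
\begin{equation}\label{eq:sym}
\big\langle (c,\;k'+S^\top c),\;(k-Sc',\;c')\big\rangle=\ip ck+\ip{k'}{c'} .
\end{equation}
Both vectors on the left look like LWE samples, with the keys in the role of the noise. The difficulty is that the two lists use the same secret, once as $S$ and once as $S^\top$. The next lemma shows that this reuse is harmless.

Let $S$ be a nonnegative integer $M\times M$ matrix and let $F:=\{0,\frac1q,\dots,\frac{q-1}q\}^M$. An \emph{$S$-sample} is a vector
\[ \big(c,\;Sc+\lfloor Sf\rfloor\big)\in\F_p^{2M}\qquad\text{with } c\leftarrow\F_p^M,\ f\leftarrow F. \]

\begin{lem}[Two-Sided Samples, Section~\ref{sec:twosided}]\label{lem:two}
Let each entry of $S$ be the sum of $M^7$ independent uniform bits. Then $n$ independent $S$-samples together with $n$ independent $S^\top$-samples are $\approx$ to $2n$ independent uniform vectors.
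\end{lem}

To apply the lemma, we use rejection sampling to give the keys the form $\lfloor Sf\rfloor$ plus independent noise.

\section{Organization}

Section~\ref{sec:tools} collects the tools that we need, including the key sampler. Sections~\ref{sec:onesided} and~\ref{sec:twosided} prove Lemmas~\ref{lem:enc} and~\ref{lem:two}. Section~\ref{sec:ov} combines them and proves our results on vectors, and Section~\ref{sec:lcs} proves our results on strings. From here on we assume $\LWE(\lambda)$ and take $n$ to be large.

\section{Technical Tools and Constructions}\label{sec:tools}

\begin{fact}[Leftover Hash Lemma \cite{HILL99}]\label{fact:lhl}
Let $A\leftarrow\Z_q^{r\times t}$, and let $k$ be uniform on a set of $K$ vectors in $\Z_q^t$. Then $(A,Ak)$ is within distance $\sqrt{q^r/K}$ of uniform.
\end{fact}

Since $(N+1)\log q=o(m)$, it follows that $(A,AR)$ is negligibly close to uniform when $A$ has at most $N+1$ rows and $R\leftarrow\{0,1\}^{m\times m}$.

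For $y\in\Z_q$ let $\rnd y:=\lfloor py/q\rfloor \bmod p$. We apply this map to vectors coordinatewise.

\begin{fact}[Flooding and Rounding]\label{fact:round}\leavevmode
\begin{enumerate}[label=(\roman*),nosep]
\item If $e\leftarrow[-E,E]$ and $t\in\Z$, then $e+t$ is within distance $|t|/E$ of $e$.
\item If $y\leftarrow\Z_q$, then $\rnd y$ is within distance $p/q$ of uniform.
\item If $y\leftarrow\Z_q$ and $t\ge1$, then with probability $1-O(tp/q)$ we have $\lfloor p(y+r)/q\rfloor\equiv\rnd y \pmod p$ for all real $r$ with $|r|\le t$.
\end{enumerate}
\end{fact}

The first two items are immediate. The third holds because $py \bmod q$ is uniform.

\subsection{Decomposition}

We use the gadget matrix $G:=I_N\otimes(1,2,\dots,2^{\lambda-1})\in\Z^{N\times m}$ of \cite{MP12}.

\begin{lem}\label{lem:dec}
For even $W'=n^{O(1)}$ there is a procedure $\Dec_{W'}$, running in time $\lambda^{O(1)}$, that maps $y\in\Z_q^N$ to a solution $k\in[0,W')^m$ of $Gk=y$. Every solution has probability $(1\pm\negl)\,q^N/W'^m$. In particular, for uniform $y$ the output is negligibly close to uniform.
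\end{lem}

\begin{proof}
Draw $h\leftarrow[0,W'/2)^m$, draw $\beta$ uniformly among the solutions in $\{0,1\}^m$ of $G\beta=y-2Gh$, and return $2h+\beta$. Each of the $N$ equations asks for the binary digits of an integer in $[0,2^\lambda)$ that lies in a given residue class. There are $(1\pm\negl)\,2^\lambda/q$ such integers, and they are easy to sample. Since $k$ determines $h$ and $\beta$, the claim follows.
\end{proof}

The next lemma is a case of the non-uniform LWE of \cite{BLMR13}.

\begin{lem}\label{lem:box}
Let $W'=n^{O(1)}$ be even and $h\leftarrow\Z_q^m$. Consider polynomially many samples $(z,\ip hz+\nu)$ with $z\leftarrow[0,W')^m$ and $\nu\leftarrow\chi$. Replacing their second components by uniform values is detected only with negligible advantage.
\end{lem}

\begin{proof}
Take LWE samples $(y,t)$ in dimension $N$ and draw one vector $h_0\leftarrow\Z_q^m$. Map each sample to $(z,t+\ip{h_0}z)$ with $z=\Dec_{W'}(y)$. If $t=\ip sy+\nu$, this is a sample for $h=G^\top s+h_0$. If $t$ is uniform, then so is the second component.
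\end{proof}

\subsection{Sampling keys}

Let $\Gamma\in\Z_q^{N\times M}$ and $g\in\Z_q^N$, and let $V$ be a subspace of $\Z_q^N$. Define $\Key(\Gamma,g,V)$ as the distribution of $k$ when $k\leftarrow\sK$ and $\nu\leftarrow\chi^N$ are conditioned on
\begin{equation}\label{eq:key}
\Gamma k+g-\nu\in V .
\end{equation}
If this event is impossible, set $k=0$. The following sampler adapts the rejection sampler of Lyubashevsky and Wichs \cite{LW15}.

\begin{lem}[Key Sampler]\label{lem:sampler}
Let $\Gamma=[A\mid AR+PG]$, where $A\in\Z_q^{N\times m}$, $R\in\{0,1\}^{m\times m}$, and $P\in\Z_q^{N\times N}$ satisfies $\mathrm{im}(P)+V=\Z_q^N$. Repeat the following round at most $\lambda$ times, and return $0$ if no round succeeds.
\begin{enumerate}[nosep]
\item Draw $z\leftarrow[0,(4m^2+m)W)^m$ and $\nu\leftarrow\chi^N$.
\item Draw $y$ uniformly from $\{y\in\Z_q^N: Az+Py+g-\nu\in V\}$.
\item Set $k^{(2)}:=\Dec_W(y)$ and $k^{(1)}:=z-Rk^{(2)}$. If $k=(k^{(1)},k^{(2)})$ lies in $\sK$, return it.
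\end{enumerate}
This takes time $\lambda^{O(1)}$, and the output is negligibly close to $\Key(\Gamma,g,V)$.
\end{lem}

\begin{proof}
We have $\Gamma k=Az+Py$, so each round produces a pair $(k,\nu)$ satisfying \eqref{eq:key}. Conversely, let $k\in\sK$ and $\nu$ satisfy \eqref{eq:key}. This pair can arise only from $z=k^{(1)}+Rk^{(2)}$, which lies in the sampled range, and from $y=Gk^{(2)}$. By the assumption on $P$, the set in step 2 is always a coset of the same subspace. By Lemma~\ref{lem:dec}, a round therefore produces $(k,\nu)$ with probability proportional to $\chi^N(\nu)$, up to a factor $1\pm\negl$.

A round succeeds whenever $z\in[mW,4m^2W)^m$. This has probability $\big(\frac{4m-1}{4m+1}\big)^m\ge\frac12$, so all rounds fail with negligible probability.
\end{proof}

\section{One-Sided Encoding}\label{sec:onesided}

In this section we prove Lemma~\ref{lem:enc}.

\subsection{Construction}

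The algorithm $\Enc$ draws $A\leftarrow\Z_q^{N\times m}$, $g\leftarrow\Z_q^N$, and $R\leftarrow\{0,1\}^{m\times m}$, and sets $\Gamma:=[A\mid AR+G]$.
\begin{itemize}
\item For each $b_j$ let $V_j:=\{b_j\otimes w: w\in\Z_q^\lambda\}$. The key $k_j$ is drawn by the sampler of Lemma~\ref{lem:sampler} with $P=I$ and $V=V_j$.
\item For each $a_i$ draw $s_i\leftarrow\chi^\lambda$, $e_i\leftarrow[-Q,Q]^M$, and $e_i'\leftarrow[-Q^2,Q^2]$. With $x_i:=a_i\otimes s_i$, the ciphertext is
\[ c_i:=\Gamma^\top x_i+e_i,\qquad \alpha_i:=\ip g{x_i}+e_i' . \]
\end{itemize}
By \eqref{eq:key} we can write $\Gamma k_j+g=b_j\otimes w_j+\nu_j$, and then
\begin{equation}\label{eq:dec}
\alpha_i+\ip{c_i}{k_j}=\ip{a_i}{b_j}\ip{s_i}{w_j}+\ip{x_i}{\nu_j}+\ip{e_i}{k_j}+e_i' \pmod q .
\end{equation}
Since $q>\lambda H^2$, the input vectors are nonzero modulo $q$, and $(i^*,j^*)$ is also the only orthogonal pair modulo $q$.

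\subsection{Masking one ciphertext}

We use a trapdoor that vanishes in the direction of one ciphertext, as in \cite{ABB10,AFV11}. For a nonzero $a\in\Z_q^\lambda$, let $P_a\in\Z_q^{N\times N}$ be any matrix whose image is $a^\perp\otimes\Z_q^\lambda$. It has two properties:
\begin{equation}\label{eq:P}
P_a^\top(a\otimes s)=0\ \text{ for all } s,\qquad\qquad \mathrm{im}(P_a)+V_j=\Z_q^N\ \text{ whenever }\ip a{b_j}\ne0 .
\end{equation}
The second holds because $a^\perp$ and $b_j$ then span $\Z_q^\lambda$.

\begin{lem}\label{lem:mask}
Draw $A,R,g$ as in $\Enc$, and let $(c,\alpha)$ be a ciphertext of $a$ computed with the matrix $\Gamma=[A\mid AR+P_aG]$. Let $u\leftarrow\Z_q^m$, $u_0\leftarrow\Z_q$, and $e\leftarrow[-Q,Q]^M$. Then polynomial-size circuits distinguish
\[ (A,R,g,\;c,\;\alpha)\qquad\text{from}\qquad \big(A,R,g,\;(u,R^\top u)+e,\;u_0\big) \]
with advantage $O(M^3/Q)$.
\end{lem}

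\begin{proof}
Let $x=a\otimes s$. By \eqref{eq:P} we have $\Gamma^\top x=(A^\top x,R^\top A^\top x)$. Cut $[A\mid g]$ into $\lambda$ blocks of $\lambda$ rows, and let $\hat A\in\Z_q^{\lambda\times(m+1)}$ be the linear combination of the blocks whose coefficients are the entries of $a$. Then $(A^\top x,\ip gx)=\hat A^\top s$. As $a\neq0$, the matrix $\hat A$ is uniform, and given $\hat A$ we can sample $[A\mid g]$ efficiently.

Replace $\hat A^\top s$ by $\hat A^\top s+\mu$ with $\mu\leftarrow\chi^{m+1}$. This shifts each coordinate of $(c,\alpha)$ by at most $m\lambda$. By Fact~\ref{fact:round}(i), the distribution changes by $O(M^3/Q)$. By LWE, we may now replace $\hat A^\top s+\mu$ by a uniform vector $(u,u_0)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:enc}}

We change the experiment in four steps. The intermediate experiments need not be efficient, except where LWE is applied. There are polynomially many uses of LWE, each at negligible cost, and the statistical errors add up to $O((nM^3+M^{13})/Q)=O(Q^{-1/2})$.

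\paragraph{Step 0: Forgetting the trapdoor.}
By Lemma~\ref{lem:sampler}, we may draw each $k_j$ from $\Key(\Gamma,g,V_j)$. Now $R$ enters only through $AR$, so by Fact~\ref{fact:lhl} we may draw $\Gamma$ uniformly.

\paragraph{Step 1: Ciphertexts without a partner.}
We treat the indices $i\ne i^*$ one at a time. By Fact~\ref{fact:lhl}, we may write the uniform matrix $\Gamma$ as $[A\mid AR+P_{a_i}G]$. Since $\ip{a_i}{b_j}\ne0$ for all $j$, by \eqref{eq:P} we may draw all keys with the sampler for $P=P_{a_i}$. Everything in the output except $(c_i,\alpha_i)$ is now efficiently generated from $(A,R,g)$ and fresh randomness. By Lemma~\ref{lem:mask}, we may replace $(c_i,\alpha_i)$ by $((u,R^\top u)+e,\,u_0)$.

Next, draw the keys from $\Key(\Gamma,g,V_j)$ again. Then $R$ enters only through $AR$ and $u^\top R$. Apply Fact~\ref{fact:lhl} to the matrix $A$ with the extra row $u^\top$. This makes $\Gamma$ uniform again, and it makes $(c_i,\alpha_i)$ uniform and independent of everything else.

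\paragraph{Step 2: The ciphertext with a partner.}
For $(i^*,j^*)$ the first term on the right of \eqref{eq:dec} vanishes. The next two terms have absolute value at most $H\lambda^4+QM^{13}$ in total, and they are independent of $e'_{i^*}$. By Fact~\ref{fact:round}(i), at cost $O(M^{13}/Q)$ we may set
\[ \alpha_{i^*}:=e'-\ip{c_{i^*}}{k_{j^*}}\qquad\text{with } e'\leftarrow[-Q^2,Q^2]. \]

The sampler for $P_{a_{i^*}}$ cannot produce the key $k_{j^*}$, so we change the order of sampling. Draw $k_{j^*}\leftarrow\sK$, $\nu\leftarrow\chi^N$, and $v\leftarrow V_{j^*}$, and set $g:=v+\nu-\Gamma k_{j^*}$. By Fact~\ref{fact:lhl}, the pair $(\Gamma,g)$ is negligibly close to uniform. Given $(\Gamma,g)$, each pair $(k_{j^*},\nu)$ satisfying \eqref{eq:key} corresponds to exactly one $v$. Hence the conditional distribution of $k_{j^*}$ is $\Key(\Gamma,g,V_{j^*})$, and the change is negligible.

Now repeat Step 1 for $c_{i^*}$ alone. The sampler is needed only for $j\ne j^*$, and it works for every $g$. We apply Lemma~\ref{lem:mask} with its components $g$ and $\alpha$ discarded, since our $g$ is computed from $\Gamma$ and fresh randomness, and $\alpha_{i^*}$ from $c_{i^*}$ and $k_{j^*}$. This makes $c_{i^*}$ uniform and independent of $\Gamma$, $g$, and the keys. Finally, restore the original order of sampling $g$ and $k_{j^*}$.

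\paragraph{Step 3: The keys.}
The ciphertexts are now generated from the keys and fresh randomness exactly as in the ideal distribution. It remains to show that the keys alone are pseudorandom. That short preimages of noisy targets can be pseudorandom also underlies \cite{CVW18}.

Undo Step 0, so that $\Gamma=[A\mid AR+G]$ and the keys come from the sampler with $P=I$. In each round we then have $y=v-g-(Az-\nu)$ with $v\leftarrow V_j$. Thus the keys depend on $A$ only through at most $n\lambda$ pairs $(z,Az-\nu)$ with independent $z$ and $\nu$. As $\chi$ is symmetric, we can apply Lemma~\ref{lem:box} to each row of $A$ and replace every $Az-\nu$ by a uniform vector.

Now $y$ is uniform and independent of $z$. By Lemma~\ref{lem:dec}, the pair $(z,k^{(2)})$ is uniform up to a negligible error. For every $R$, each $k\in\sK$ arises from exactly one such pair. Hence the keys are independent and uniform in $\sK$. \qed

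\section{Two-Sided Samples}\label{sec:twosided}

In this section we prove Lemma~\ref{lem:two}. We first show that a few linear measurements of $S$ from both sides cannot tell it from a uniform matrix.

\begin{lem}\label{lem:lhl2}
Let $B,B'\leftarrow\Z_q^{M\times\lambda}$ and let $S$ be as in Lemma~\ref{lem:two}. The distribution of $(B,B',SB,S^\top B')$ changes negligibly if $S$ is instead uniform in $\Z_q^{M\times M}$.
\end{lem}

\begin{proof}
Let $\beta\leftarrow\{0,1\}^M$. By Fact~\ref{fact:lhl} and Markov's inequality, for all but a negligible fraction of the matrices $B$, the vector $B^\top\beta$ is within distance less than $q^{-\lambda}$ of uniform. It then takes every value. For each unit vector $\mathbf e_r$ we can thus choose $\beta_r\in\{0,1\}^M$ such that $t_r:=2M\mathbf e_r-\beta_r$ satisfies $B^\top t_r=0 \bmod q$. We have $\|t_r\|_1\le3M$, and $t_1,\dots,t_M$ are linearly independent over $\mathbb R$ by diagonal dominance. Choose $t_1',\dots,t_M'$ for $B'$ in the same way.

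Fix such $B,B'$. A uniform $S$ gives the uniform distribution on the image of the linear map $S\mapsto(SB,S^\top B')$. The nontrivial characters of this image are the functions
\[ S\mapsto\exp\Big(\frac{2\pi \mathrm i}{q}\sum_{r,s}Z_{rs}S_{rs}\Big)\qquad\text{with } Z=XB^\top+B'Y^\top\ne0,\quad X,Y\in\Z_q^{M\times\lambda}. \]
The distance between the two distributions is at most the sum of the absolute expectations of these characters under the original distribution of $S$.

Represent the entries of $Z$ in $(-q/2,q/2)$. For all $r,s$ we have $t_r'^\top Zt_s=0\bmod q$. If all entries of $Z$ had absolute value less than $q/(9M^2)$, these equations would hold over $\Z$, which forces $Z=0$. So some entry has $|Z_{rs}|\ge q/(9M^2)$. The entries of $S$ are independent, and $|\cos\pi x|\le e^{-\pi^2x^2/2}$ for $|x|\le1/2$. Hence the absolute expectation of the character is at most
\[ |\cos(\pi Z_{rs}/q)|^{M^7}\le e^{-M^3/20}. \]
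There are at most $q^{2M\lambda}=e^{o(M^2)}$ characters, so the sum is negligible.
\end{proof}

The rest of the proof combines the lossy-sample technique of \cite{GKPV10} with rounding as in \cite{BPR12}.

\begin{proof}[Proof of Lemma~\ref{lem:two}]
We describe each change for the $S$-samples and make the symmetric change for the $S^\top$-samples. Every row and column of $S$ has sum at most $M^8$. Except with negligible probability, none of them is zero.

\emph{(1) Passing to $\Z_q$.} Regard $c$ as a vector in $[0,p)^M$. Then $q(c+f)$ is uniform in $[0,pq)^M$, so $c+f=(pv+\xi)/q$ with $v\leftarrow[0,q)^M$ and $\xi\leftarrow[0,p)^M$. The sample equals $(\lfloor c+f\rfloor,\lfloor S(c+f)\rfloor)$ modulo $p$. Each coordinate of $v$ and of $Sv$ is uniform modulo $q$. By Fact~\ref{fact:round}(iii) with $t=M^8$, we may replace the sample by $(\rnd v,\rnd{Sv})$.

\emph{(2) Lossy samples.} Draw $B\leftarrow\Z_q^{M\times\lambda}$ once for all $S$-samples, and $B'$ once for all $S^\top$-samples. By LWE, we may replace each $v$ by $Bz+\mu$, with fresh $z\leftarrow\Z_q^\lambda$ and $\mu\leftarrow\chi^M$.

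\emph{(3) Removing $S$ from the noise.} Except with negligible probability, no row of $SB$ is zero, and then each coordinate of $SBz$ is uniform. Let $\mu'\leftarrow\chi^M$. Both $Sv$ and $SBz+\mu'$ differ from $SBz$ by at most $M^9$ in each coordinate. By Fact~\ref{fact:round}(iii), we may replace the sample by
\[ \big(\rnd{Bz+\mu},\;\rnd{SBz+\mu'}\big). \]

\emph{(4) A uniform secret.} All $2n$ samples now depend on $S$ only through $SB$ and $S^\top B'$. By Lemma~\ref{lem:lhl2}, we may take $S$ to be uniform in $\Z_q^{M\times M}$.

\emph{(5) One side at a time.} Before rounding, the $S$-samples are LWE samples for the $2M\times\lambda$ matrix with blocks $B$ and $SB$. Consider an LWE challenge with uniform blocks $B$ and $B_2$. Except with negligible probability $B$ has rank $\lambda$. We can then draw $S$ uniformly subject to $SB=B_2$, which gives $(B,S)$ the right joint distribution. Knowing $S$, we can generate the $S^\top$-samples ourselves. So by LWE we may replace the $S$-samples by rounded uniform vectors. The same argument then applies to the $S^\top$-samples, and Fact~\ref{fact:round}(ii) finishes the proof.

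The errors from rounding add up to $O(nM^{10}p/q)$, and all other errors are negligible.
\end{proof}

\section{Hardness for Orthogonal Vectors}\label{sec:ov}

\subsection{Uniformization}

\begin{proof}[Proof of Theorem~\ref{thm:unif}]
Let $\sK^-$ be the box obtained from $\sK$ by lowering each upper bound by $M^8$. Its relative size is $\kappa:=|\sK^-|/|\sK|\ge(1-M^{-2})^M\ge1/2$. On input lists $\sA,\sB$, the algorithm proceeds as follows.
\begin{enumerate}
\item Run $\Enc(\sA,\sB)$ to get ciphertexts $(c_i,\alpha_i)$ and keys $k_j$. Independently, run $\Enc(\sB,\sA)$ to get ciphertexts $(c_j',\alpha_j')$ and keys $k_i'$. Apply $\rnd\cdot$ to all ciphertexts, and denote the results by bars.
\item Draw $S$ as in Lemma~\ref{lem:two}, draw $t\leftarrow\F_p$, and draw a guess $\eta\leftarrow[-3M^{13},3M^{13}]$. Form the following vectors in $\F_p^d$:
\begin{align*}
u_i&:=\big(1,\ \ \bar\alpha_i+t-\eta,\ \ \bar c_i,\ \ k_i'+S^\top\bar c_i\big),\\
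v_j&:=\big(\bar\alpha_j'-t,\ \ 1,\ \ k_j-S\bar c_j',\ \ \bar c_j'\big).
\end{align*}
\item For each vector draw a fresh $f\leftarrow F$. Keep $u_i$ if $k_i'-\lfloor S^\top f\rfloor\in\sK^-$, and keep $v_j$ if $k_j-\lfloor Sf\rfloor\in\sK^-$. Replace all other vectors by fresh uniform vectors.
\item Multiply each kept vector by an independent uniform element of $\F_p\setminus\{0\}$. Pad both lists to length $n$ with uniform vectors, and permute each list at random.
\end{enumerate}
This takes time $n\lambda^{O(1)}$. By Lemma~\ref{lem:enc}, at an additive cost of $O(Q^{-1/2})$ in the success probability, we may assume that both encodings have the ideal distribution.

\emph{The guess.} We have $\alpha_{i^*}+\ip{c_{i^*}}{k_{j^*}}\equiv e' \pmod q$ with $|e'|\le Q^2$. Multiplying by $p/q$ and rounding gives $\bar\alpha_{i^*}+\ip{\bar c_{i^*}}{k_{j^*}}\equiv\eta_1\pmod p$ for an integer $\eta_1$ with
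\[ |\eta_1|\le pQ^2/q+1+\|k_{j^*}\|_1\le M^{13}+2 . \]
The second encoding gives an integer $\eta_2$ in the same way. By \eqref{eq:sym}, we have $\ip{u_{i^*}}{v_{j^*}}=\eta_1+\eta_2-\eta$. The event $\eta=\eta_1+\eta_2$ has probability $1/(6M^{13}+1)$ whatever the other random choices are, so it is independent of them.

\emph{The filter.} For all $S$ and $f$ we have $\lfloor Sf\rfloor+\sK^-\subseteq\sK$. Hence $v_j$ is kept with probability exactly $\kappa$, whatever $S$ and $f$ are. Given that it is kept, $f$ is still uniform, and $k_j-\lfloor Sf\rfloor$ is uniform in $\sK^-$ and independent of $S$ and $f$. The same holds for $u_i$.

Let $\mathcal E$ be the event that the guess is correct and that $u_{i^*}$ and $v_{j^*}$ are kept. Then
\[ \Pr[\mathcal E]=\frac{\kappa^2}{6M^{13}+1}\ge\lambda^{-40}. \]
Condition on $\mathcal E$ and on the set of kept vectors. We show that the output is then indistinguishable from $\Pl_p$, even given the position of $(i^*,j^*)$.

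\emph{The last $2M$ coordinates.} By Fact~\ref{fact:round}(ii), we may treat rounded uniform values as uniform. The last $2M$ coordinates of a kept $u_i$ are then an $S^\top$-sample plus an independent shift. Those of a kept $v_j$ are an $S$-sample with $c=-\bar c_j'$, up to a sign, a reordering, and an independent shift.

\emph{The first two coordinates.} Each vector has one constant entry among its first two. The other entry is uniform and independent of the rest for $u_i$ with $i\ne i^*$, because of $\bar\alpha_i$. The same holds for $v_j$ with $j\ne j^*$ because of $\bar\alpha_j'$, and for $v_{j^*}$ because of $t$. The remaining entry of $u_{i^*}$ is determined by $\ip{u_{i^*}}{v_{j^*}}=0$.

Thus the kept vectors are efficiently generated from the samples of Lemma~\ref{lem:two}, and we may replace these samples by uniform vectors. The kept vectors are then uniform subject to their constant entries and to $\ip{u_{i^*}}{v_{j^*}}=0$. After step 4, the output is distributed as $\Pl_p$ conditioned on at most $2n$ particular entries being nonzero. This condition has probability $1-O(n/p)=1-O(1/n)$.

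Altogether, the orthogonal pair is reported with probability at least $\lambda^{-40}(\gamma-O(1/n))-O(Q^{-1/2})$. Since $Q^{-1/2}\le\lambda^{-40}/n$, the theorem follows.
\end{proof}

\subsection{Search and decision}

In the next two lemmas, $n'\le n$ and $n\le T\le n^2$. The prime $p$ is random in a fixed interval $[h,2h]\subseteq[n^2,n^4]$, and probabilities include its choice.

\begin{lem}[Search]\label{lem:search}
If an algorithm running in time $T$ reports the planted position of $\Pl_p(n,n')$ with probability $\gamma\ge n^{-1/2}$, then $\Z$-OV in dimension $\lambda$ can be solved in time $(n/n')\,T\lambda^{O(1)}/\gamma$.
\end{lem}

\begin{proof}
Given an instance from $\Pl_p$, cut the second list into $\lceil n/n'\rceil$ groups, pad the last group to size $n'$ with uniform vectors, and permute each group at random. The first list together with the group containing the planted vector is distributed as $\Pl_p(n,n')$. Running the algorithm on every group thus reports the planted position of $\Pl_p$ with probability at least $\gamma$.

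Now consider a $\Z$-OV instance that has an orthogonal pair. We may assume that it has no zero vector. Draw $r,r'\leftarrow[0,\lceil\log_2n\rceil+1]$. Retain each vector of the first list with probability $2^{-r}$ and each vector of the second list with probability $2^{-r'}$. For a suitable $r$, with constant probability exactly one retained vector of the first list has a partner in the original second list. For a suitable $r'$, with constant probability exactly one of its partners is retained. So exactly one orthogonal pair remains with probability $\Omega(1/\log^2n)$.

Apply Theorem~\ref{thm:unif}, run the algorithm, and test every reported pair on the original vectors. This finds an orthogonal pair with probability $\Omega(\gamma/(\lambda^{40}\log^2n))$. Repeating $O(\lambda^{41}/\gamma)$ times gives the claim.
\end{proof}

The reduction from search to decision resamples random subsets of the vectors, as in \cite{ASSVV24,KPR25}.

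\begin{lem}[Decision]\label{lem:decision}
Suppose that a test $D$ runs in time $T$, and that its acceptance probability on $\Pl_p(n,n')$ exceeds that on $\Un_p(n,n')$ by $\gamma\ge n^{-1/3}$. Then $\Z$-OV in dimension $\lambda$ can be solved in time $(n/n')\,T\lambda^{O(1)}/\gamma^3$.
\end{lem}

\begin{proof}
Let $I\leftarrow\Pl_p(n,n')$. For $\sigma\leftarrow\{-1,1\}^n$, let $I_\sigma$ arise from $I$ by resampling every $u_i$ with $\sigma_i=-1$. Define $\theta_i(I):=\E[\sigma_iD(I_\sigma)]$, where $D$ takes values in $\{0,1\}$. We have $\theta_i\le1/2$, and $\sum_i\theta_i^2\le1$ by Bessel's inequality.

Given $\sigma_{i^*}=1$, the instance $I_\sigma$ is distributed as $\Pl_p(n,n')$. Given $\sigma_{i^*}=-1$, it is distributed as $\Un_p(n,n')$. Both statements hold up to a negligible error caused by zero vectors. Hence $\E[\theta_{i^*}]\ge\gamma/2-\negl$, and so $\theta_{i^*}\ge\gamma/4$ with probability at least $\gamma/4$.

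Using $O(\gamma^{-2}\log n)$ runs of $D$, estimate all $\theta_i$ within $\gamma/16$ with high probability. At most $256/\gamma^2$ indices have an estimate of at least $\gamma/8$. For each of them, report all $n'$ pairs containing it. This takes time $T\lambda^{O(1)}/\gamma^2$ and reports the planted position with probability at least $\gamma/5$. The argument of Lemma~\ref{lem:search}, which only needs a polynomial running time, finishes the proof.
\end{proof}

\subsection{The uniform distribution}\label{sec:ovhard}

Fix a prime $p\in[4n^2,8n^2]$ and let $\mu:=n^2/p$, so that $1/8\le\mu\le1/4$. Let $Z$ be the number of orthogonal pairs in an instance from $\Un_p$. A given pair is orthogonal with probability $(1+o(1))/p$, and two given distinct pairs are both orthogonal with probability $(1+o(1))/p^2$. Therefore
\begin{equation}\label{eq:moments}
\E Z=(1+o(1))\mu\qquad\text{and}\qquad \frac{\E Z^2}{(\E Z)^2}\le1+\frac1\mu+o(1)\le9+o(1).
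\end{equation}
In particular, $\Pr[Z>0]\ge1/9-o(1)$.

\begin{proof}[Proof of Theorem~\ref{thm:ov}]
Suppose that an algorithm outputs an orthogonal pair of $\Un_p$ with probability $\gamma_p$. On $\Pl_p$, it outputs the planted position with probability
\[ \frac1{n^2}\sum_{i,j}\frac{\Pr_{\Un_p}[\text{the output is }(i,j)\text{ and }\ip{u_i}{v_j}=0]}{\Pr_{\Un_p}[\ip{u_i}{v_j}=0]}=\frac{\gamma_p}{\E Z}\ge\gamma_p . \]
Average over $p$ and apply Lemma~\ref{lem:search}. This solves OV in dimension $\lambda$ in time $T\lambda^{O(1)}/\gamma=O(n^{2-\varepsilon})$, which contradicts $\OVH(\lambda)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
An algorithm for (ii) solves (iii), since $\Pr[Z>0]\ge1/9-o(1)$.

Suppose that (iii) can be solved in time $n^{2-\varepsilon}d^{O(1)}$, and let $\lambda=\lceil n^\delta\rceil$ for a small $\delta$. The previous proof solves $\Z$-OV in time $n^{2-\varepsilon/2}$ in dimension $\lambda$, and by padding in every smaller dimension. In dimension $d>\lambda$, exhaustive search takes time $O(n^2d)\le n\cdot d^{O(1)}$. This gives (i).

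To get (ii) from (i), let $h:=\lceil\log_2p\rceil$. Replace each left vector $u$ by its $dh$ binary digits. Replace each right vector $v$ by the entries of $2^rv\bmod p$ for $0\le r<h$. The integer inner product of the new vectors is congruent to $\ip uv$ modulo $p$ and lies in $[0,dhp)$. For each $z\in[0,dh)$, append $1$ to the left vectors and $-zp$ to the right vectors, and solve $\Z$-OV.
\end{proof}

\section{Hardness for LCS}\label{sec:lcs}

\subsection{Gadgets}

We use two known reductions. An instance of \emph{LCS-Pair} consists of two lists of binary strings, called gadgets, and integers $\rho_0>\rho_1$. Gadgets in the same list have the same length. Every pair of gadgets from different lists has LCS length either equal to $\rho_1$ or at least $\rho_0$. The question is whether some pair reaches $\rho_0$.

\begin{lem}[{\cite{AHVW16}, see also \cite[Section 12]{BK18}}]\label{lem:bp}
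Consider a branching program of constant width and length $T$ on inputs $(u,v)$. There are maps $X,Y$ into binary strings of fixed lengths $T^{O(1)}$ and integers $\rho_0>\rho_1$, all computable in time $T^{O(1)}$, with the following property. If the program accepts $(u,v)$, then $L(X(u),Y(v))\ge\rho_0$. Otherwise $L(X(u),Y(v))=\rho_1$.
\end{lem}

\begin{lem}[{\cite{BK15} and \cite[Sections 9, 10, and 12]{BK18}}]\label{lem:or}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item From an LCS-Pair instance with two lists of equal size, we can compute in linear time binary strings $x,y$ and a threshold $\rho$ such that the answer is yes if and only if $L(x,y)\ge\rho$. The string $x$ concatenates gadgets of the first list with fixed separators, and $y$ does the same for the second list.
\item For every non-trivial parameter setting with $\tau(\ell)=\ell^{1+\Omega(1)}$ there is a constant $\beta\in(0,1]$ with the following property. LCS-Pair with lists of sizes $n$ and $\lceil n^\beta\rceil$ and gadgets of length $n^{o(1)}$ reduces to comparing $L(x,y)$ with a threshold, for one instance $x,y$ of the setting. Its size $\ell$ satisfies $\tau(\ell)=n^{1+\beta+o(1)}$, and the reduction takes time $\ell^{1+o(1)}$.
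\end{enumerate}
\end{lem}

For a fixed $p$, the predicate $\ip uv\equiv0\pmod p$ has a circuit of depth $O(\log\lambda)$. Indeed, the inner product is congruent to a sum of $d\lceil\log_2p\rceil^2$ terms, each a product of two input bits and a constant in $[0,p)$. Carry-save addition computes this sum in depth $O(\log\lambda)$, and we compare it with all $\lambda^{O(1)}$ possible multiples of $p$ in parallel. Barrington's theorem \cite{Bar89} turns the circuit into a branching program of width $5$ and length $\lambda^{O(1)}$, in time $\lambda^{O(1)}$.

By Lemma~\ref{lem:bp}, an $\F_p$-OV instance thus becomes an LCS-Pair instance with gadgets of length $\lambda^{O(1)}$. Each gadget depends only on $p$ and on one vector.

\subsection{Binary strings}

\begin{proof}[Proof of Theorem~\ref{thm:lcs}]
Both distributions draw vectors and turn them into strings by Lemmas~\ref{lem:bp} and~\ref{lem:or}(i). An LCS algorithm then gives a test on vectors, which accepts if the returned value is at least $\rho$. Whenever the algorithm is correct, the test accepts exactly the instances with an orthogonal pair. We may assume $n^{2-\varepsilon}/\lambda^C\ge n$ or, otherwise, that the algorithm builds only the gadgets it reads. In both cases the test is slower than the algorithm by a factor $\lambda^{O(1)}$ at most.

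(i) For $\mathcal D_1$, take a random prime $p\in[4n^2,8n^2]$ and draw the vectors from $\Un_p$. Given $p$, the two strings are independent. Suppose that the algorithm errs with probability at most $0.01$. Then the test accepts $\Un_p$ with probability at most $\E Z+0.01\le0.27$. The distribution $\Pl_p$ has density $Z/\E Z$ with respect to $\Un_p$. By \eqref{eq:moments} and the Cauchy--Schwarz inequality, the algorithm errs on $\Pl_p$ with probability at most $\sqrt{0.01\,(9+o(1))}\le0.31$. So the test accepts $\Pl_p$ with probability at least $0.69$, and its advantage is at least $0.4$.

(ii) For $\mathcal D_2$, take a random prime $p\in[n^3,2n^3]$ and draw the vectors from $\Un_p$ or from $\Pl_p$, with probability $1/2$ each. An instance from $\Un_p$ has an orthogonal pair with probability $O(1/n)$. So success probability $1/2+\gamma$, with $\gamma=n^{-\varepsilon/4}$, gives a test with advantage $2\gamma-O(1/n)\ge\gamma$.

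A test can have advantage $\gamma$ only if it reads both planted vectors with probability $\gamma-\negl$, which takes time $\Omega(\gamma n)$. So we may assume $\lambda^C=O(n^{1-\varepsilon}/\gamma)$, with $\gamma=0.4$ in case (i). For large $C$, Lemma~\ref{lem:decision} now solves OV in dimension $\lambda$ in time
\[ (n^{2-\varepsilon}/\lambda^C+n)\,\lambda^{O(1)}/\gamma^3=n^{2-\Omega(1)}, \]
which contradicts $\OVH(\lambda)$.
\end{proof}

The reduction of \cite{AHVW16} also applies to the edit distance of binary strings, so Theorem~\ref{thm:lcs} holds for edit distance with the same proof.

\subsection{All parameter settings}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Let $\beta$ be given by Lemma~\ref{lem:or}(ii) and set $n':=\lceil n^\beta\rceil$. Take a random prime $p\in[n^3,2n^3]$ and draw vectors from $\Un_p(n,n')$ or from $\Pl_p(n,n')$, with probability $1/2$ each. Since $\lambda=n^{o(1)}$, their gadgets have length $n^{o(1)}$. Lemma~\ref{lem:or}(ii) turns them into an instance of the setting in time $\ell^{1+o(1)}$.

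Suppose that an algorithm is correct on this distribution with probability $2/3$ and runs in time $\tau(\ell)^{1-\varepsilon}$. We obtain a test with advantage $1/3-o(1)$ and running time $\tau(\ell)^{1-\varepsilon}+\ell^{1+o(1)}$. As $\tau$ is polynomially superlinear, this is at most $n^{1+\beta-\varepsilon'}$ for some $\varepsilon'\in(0,\beta)$. By Lemma~\ref{lem:decision}, OV in dimension $\lambda$ can be solved in time $(n/n')\,n^{1+\beta-\varepsilon'+o(1)}=n^{2-\varepsilon'+o(1)}$. This contradicts $\OVH(\lambda)$.
\end{proof}

\end{document}
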